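\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\Hc}{\mathcal H_{\rm c}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ran}{\operatorname{Ran}}

\title[Long-range scattering in a crystal]
{Asymptotic completeness and its failure for long-range perturbations of periodic Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the pair $\big(P=P_0+\varphi(x),\,P_0=-\Delta+V(x)\big)$ on $\R^n$, where $V$ is smooth and periodic and $\varphi$ is a symbol of order $-\delta$, $\delta\le1$. G\'erard and Nier constructed modified wave operators for this pair in 1998, and their completeness has remained open because of band crossings. We prove completeness when $\varphi$ has a Coulomb tail, or more generally an analytic tail of order $-1$, in every dimension and with no assumption on the bands. The exponent is optimal: for $n\ge3$ and every $\delta<1$, completeness fails for a suitable $\varphi$ with an analytic tail as soon as two bands have a non-degenerate crossing of codimension two. The missing states spiral to infinity and have no asymptotic velocity. For $n\le2$, completeness holds for all $\delta>1/2$.
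\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Our purpose is to decide when asymptotic completeness holds for long-range perturbations of a periodic Schr\"odinger operator:
\begin{equation}
P=P_0+\varphi(x),\qquad P_0=-\Delta+V(x).
\end{equation}
Throughout, $V\in C^\infty(\R^n;\R)$ is invariant under a lattice $\Gamma$.

The operator $P$ models an electron scattered by an impurity in a crystal. A charged impurity produces a potential which decays only like $|x|^{-1}$. We therefore take $\varphi\in C^\infty(\R^n;\R)$ such that, for some $\delta\in\,]\frac12,1]$,
\begin{equation}\tag{H1}
|\partial^\alpha\varphi(x)|\le C_\alpha\langle x\rangle^{-\delta-|\alpha|},\qquad\alpha\in\mathbb N^n .
\end{equation}
Let $\lambda_p(k)$ be the band functions of $P_0$. The Dollard dynamics $U_D(t)$ is the unitary operator which multiplies the Bloch wave of band $p$ and quasi-momentum $k$ by
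\begin{equation}\label{dollard}
\exp\Big(-it\lambda_p(k)-i\int_1^t\varphi\big(s\nabla\lambda_p(k)\big)\,ds\Big).
\end{equation}
The modified wave operator is the strong limit
\begin{equation}\label{wave}
\Omega=\lim_{t\to+\infty}e^{itP}U_D(t).
\end{equation}
It is called \emph{complete} if its range is $\Hc(P)$, the orthogonal complement of the eigenvectors of $P$. Negative times are obtained by complex conjugation.

For $V=0$ the theory goes back to Dollard \cite{Do} and is well understood. Suitably modified wave operators exist and are complete for every $\delta>0$, and every state has an asymptotic velocity; see \cite[Chapter 30]{Ho} and \cite{DG}.

For $V\neq0$, short-range scattering was developed in \cite{Th,BY,GN2}. G\'erard and Nier \cite{GN1,GN2} also treated long-range $\varphi$. They proved a Mourre estimate outside a discrete set of energies, and constructed the asymptotic quasi-momentum and modified wave operators. Completeness was left open. The difficulty is that the quasi-momentum of a state might converge, with positive probability, to the set where bands cross. If $n\ge3$ this set can meet the Fermi surface for a whole interval of energies, so it cannot be removed by an energy cut-off. Later work concerns lattice models. Nakamura \cite{Na} constructed modified wave operators on $\mathbb Z^n$. Tadano proved completeness on $\mathbb Z^n$, where there is one band, and on the hexagonal lattice, where the bands cross at a single energy \cite{Ta1,Ta2}. To our knowledge the problem was open for general crystals even for the Coulomb potential, and no counterexample was known for any $\delta$.

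We show that the answer changes exactly at the Coulomb rate. For analytic tails of order $-1$, the operator $\Omega$ is complete whatever the crossings are (Theorem \ref{A}). For each $\delta<1$ and $n\ge3$ it can be incomplete, and no other choice of the phase in \eqref{dollard} repairs this (Theorem \ref{B}).

The starting point is the method used by Dimassi and Zerzeri \cite{DZ} for the spectral shift function of $P_0+\varphi(hx)$, which builds on \cite{GMS,DS}. One replaces the operator by an effective Hamiltonian with symbol $\lambda(k)+\varphi(x)$, and turns a property of its classical flow into a positive commutator. In \cite{DZ} the band is simple and the flow is non-trapping. We apply the method at time $t$ and at distance $t^{-\delta}$ from a crossing, where the semi-classical parameter is $h=t^{\delta-1}$. If $\delta<1$, the flow at this scale can be trapping, and the quantum particle follows it. If $\delta=1$, then $h$ does not tend to zero, and the uncertainty principle forbids trapping.

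Related ideas have appeared for other operators. Yafaev \cite{Ya} found additional channels in long-range three-body scattering. Herbst and Skibsted \cite{HS} used the uncertainty principle to exclude channels. Spiralling attractors for long-range magnetic fields were studied in \cite{CHS}.

{\sl Plan of the paper.} Section \ref{statements} collects the facts we need about the bands, states the theorems and sketches the arguments. In Section \ref{proofs} we fix notation, introduce the effective Hamiltonian and prove propagation estimates (Subsections \ref{notation}--\ref{prop}). Theorem \ref{A} is proved in Subsection \ref{pA} and Theorem \ref{B} in Subsection \ref{pB}.

\section{Statements}\label{statements}

\subsection{Preliminaries}

Let $\Gamma^*$ be the dual lattice, $\T=\R^n/\Gamma$ with normalized measure, and $\T^*=\R^n/\Gamma^*$. With $\hat\psi$ the unitary Fourier transform, put
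$$
\cU\psi(k)=\sum_{\gamma^*\in\Gamma^*}\hat\psi(k+\gamma^*)e^{i\gamma^*\cdot x}\in L^2(\T),\qquad k\in\R^n.
$$
Then $\|\psi\|^2=\int_{\T^*}\|\cU\psi(k)\|^2dk$, and $P_0$ acts on $\cU\psi(k)$ as $P_0(k)=(D+k)^2+V$, with eigenvalues $\lambda_1(k)\le\lambda_2(k)\le\cdots$. If $g$ is a function on $\T^*$, the Fourier multiplier $g(D)$ acts as multiplication by $g(k)$, so it commutes with $P_0$. By Thomas' theorem \cite{Th}, no $\lambda_p$ is constant on an open set and $P_0$ is absolutely continuous.

Let $\Sigma=\{(k,E)\in\T^*\times\R;\ E\in\sigma(P_0(k))\}$.

\begin{definition}
A point $(k_0,E_0)\in\Sigma$ of multiplicity $N$ is \emph{regular} if, for $k$ near $k_0$, there are $N$ orthonormal eigenvectors of $P_0(k)$ which depend smoothly on $k$ and whose eigenvalues equal $E_0$ at $k_0$. The other points form a closed set $\Sigma_{\rm s}$.
\end{definition}

The use of a stratification in the next lemma comes from \cite{GN1}.

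\begin{lemma}\label{strat}
\begin{itemize}
\item[a)] The projection of $\Sigma_{\rm s}$ on $\T^*$ is covered by countably many compact sets $K$ with the following property:
\begin{equation}\label{K}
\text{there is } g\in C^\infty(\T^*;\R)\text{ such that } g=0\text{ and }\nabla g\ne0\text{ on }K.
\end{equation}
\item[b)] There is a closed discrete set $\mathcal T\subset\R$ such that, for each $E_0\notin\mathcal T$, there are an open interval $I\ni E_0$ and $X\in C^\infty(\T^*;\R^n)$ with
\begin{equation}\label{micro}
1_I(P_0(k))\,X(k)\cdot\nabla_kP_0(k)\,1_I(P_0(k))\ge\tfrac12\,1_I(P_0(k))\quad\text{for all }k.
\end{equation}
\item[c)] If $n\le2$, then $\Sigma_{\rm s}$ is countable.
\end{itemize}
\end{lemma}

\begin{proof}
Near a point of $\Sigma$, analytic perturbation theory reduces $P_0(k)$ to an analytic Hermitian matrix $H(k)$. So the points of multiplicity at least $N$ form a real analytic set. By the stratification theorem \cite{Ha}, $\Sigma$ is a locally finite union of connected analytic submanifolds, on each of which the multiplicity is constant and $E$ is either constant or without critical points. Along a curve $(k(s),E(s))$ in a stratum the eigenprojector $\Pi(s)$ is smooth. Differentiating $(P_0(k)-E)\Pi=0$ gives
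\begin{equation}\label{FH}
\Pi\,\big(\dot k\cdot\nabla_kP_0(k)\big)\,\Pi=\dot E\,\Pi .
\end{equation}

a) By \eqref{FH}, the projection of each stratum to $\T^*$ is an immersion. A stratum of dimension $n$ is locally the graph of an eigenvalue of constant multiplicity, so its points are regular. The other strata project onto countable unions of submanifolds of positive codimension.

b) Let $\mathcal T$ be the set of values of $E$ on the strata where $E$ is constant, and let $E_0\notin\mathcal T$. At a point $(k_0,E_0)\in\Sigma$ the stratum has a tangent vector $(X_0,1)$. By \eqref{FH} and continuity, \eqref{micro} holds with $X=X_0$ for $k$ near $k_0$ and $I$ small. If $(k_0,E_0)\notin\Sigma$, it holds trivially near $k_0$. A finite partition of unity on $\T^*$ gives $X$.

c) We need only treat a stratum of dimension one when $n=2$. In local analytic coordinates it lies over the line $k_1=0$. We claim that an analytic Hermitian matrix $H(k)$ has an analytic orthonormal eigenbasis near all but countably many points of this line. This is clear if $H$ is scalar. Otherwise its traceless part is locally $k_1^jH'(k)$, where $H'$ is analytic, traceless, and non-zero on the line outside a discrete set. Near a point where $H'\ne0$, the matrices $H'$ and $H$ split analytically into smaller blocks. The claim follows by induction on the size.
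\end{proof}

The proof of a) also shows that, near almost every $k$, each $\lambda_p$ is analytic and has constant multiplicity. Thus \eqref{dollard} is well defined, and $\nabla\lambda_p\neq0$ almost everywhere.

\subsection{Results}

We say that $\varphi\in C^\infty(\R^n;\R)$ has an \emph{analytic tail of order $-1$} if there is $C>0$ such that
\begin{equation}\tag{H2}
\limsup_{|x|\to\infty}|x|^{1+|\alpha|}|\partial^\alpha\varphi(x)|\le C^{1+|\alpha|}\alpha!\qquad\text{for every }\alpha\in\mathbb N^n.
\end{equation}
This implies (H1) with $\delta=1$. It holds if, for large $|x|$, $\varphi(x)=Z/|x|$ or $\varphi(x)=Z(x\cdot Mx)^{-1/2}$, with any $Z\in\R$ and $M>0$. One may add any smooth $\varphi_1$ with $\partial^\alpha\varphi_1=o(|x|^{-1-|\alpha|})$ for all $\alpha$.

\begin{theorem}[Completeness]\label{A}
Let $V$ be any smooth real periodic potential. Under {\rm(H1)} the limit \eqref{wave} exists and $P\Omega=\Omega P_0$. Moreover $\Ran\Omega=\Hc(P)$ in each of the following cases:
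\begin{itemize}
\item[a)] $n$ is arbitrary and {\rm(H2)} holds;
\item[b)] $n\le2$.
\end{itemize}
\end{theorem}

\begin{remark}\rm
The singular potential $Z/|x|$, $n\geq3$, is covered too. Let $P'=P_0+Z/|x|$ and take $\varphi$ smooth and equal to $Z/|x|$ for $|x|\ge1$. For bounded $I$, the operator $1_I(P)$ maps $L^2$ into every Sobolev space, so $1_I(P')(P'-P)1_I(P)$ is of trace class. By Birman's theorem \cite[Theorem XI.10]{RS}, the wave operators of $(P',P)$ exist and are complete. Hence $\lim e^{itP'}U_D(t)$ exists, and its range is the absolutely continuous subspace of $P'$.
\end{remark}

For the negative result we make the following assumption on $P_0$.
\begin{itemize}
\item[(H3)] Some $P_0(k_0)$ has a double eigenvalue which splits, for $k$ near $k_0$, into $m(k)\pm|q(k)|$. Here $m$ and $q=(q_1,q_2)$ are smooth and real, $q(k_0)=0$, and $\nabla q_1,\nabla q_2,\nabla m$ are linearly independent at $k_0$.
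\end{itemize}
For $n=3$ this is a line of conical crossings along which the energy varies.

\begin{theorem}[Incompleteness]\label{B}
Assume {\rm(H3)} and let $\frac12<\delta<1$. There is $\varphi$ satisfying {\rm(H1)}, and even
\begin{equation}\label{an}
|\partial^\alpha\varphi(x)|\le C^{1+|\alpha|}\alpha!\,|x|^{-\delta-|\alpha|},\qquad |x|\ge C,\ \alpha\in\mathbb N^n,
\end{equation}
and there is $\psi\in\Hc(P)$, with the following properties.
\begin{itemize}
\item[a)] There are no $f\in L^2(\R^n)$ and unitary operators $U_0(t)$ commuting with the translations of $\Gamma$ such that $\|e^{-itP}\psi-U_0(t)f\|\to0$ as $t\to+\infty$.
\item[b)] The distribution of $x/t$ in the state $e^{-itP}\psi$ has no weak limit as $t\to+\infty$.
\end{itemize}
In particular, $\Ran\Omega$ has infinite codimension in $\Hc(P)$.
\end{theorem}

\begin{remark}\rm
Assumption (H3) can be met in every dimension $n\ge3$. By \cite{FW} there is a smooth honeycomb potential $V(x')$ on $\R^2$ with a double eigenvalue $E_D$ at some $k'_0$, which splits as $E_D\pm v|k'-k'_0|(1+o(1))$ with $v>0$. The two eigenvalues have the form $m_0\pm\sqrt d$ with $m_0,d$ analytic, and the Morse lemma gives $d=q_1^2+q_2^2$ with independent $\nabla q_1,\nabla q_2$. Regard $V$ as a function of $(x',x'')\in\R^n$ with a very small period in $x''$, and take $k_0=(k'_0,k_0'')$ with $k_0''\ne0$. Then (H3) holds with $m=m_0(k')+|k''|^2$.
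\end{remark}

The potentials of Theorem \ref{B} also satisfy the bounds in (H1) for every smaller $\delta>0$. We do not decide the case of non-analytic symbols of order exactly $-1$ when $n\ge3$, nor the case $\delta\le\frac12$ when $n\le2$.

\subsection{Outline of the proofs}

A scattering state lives in $ct\le|x|\le Ct$, where the force is $\cO(t^{-1-\delta})$. So its quasi-momentum converges at the rate $t^{-\delta}$. If the limit avoids the crossings, the effective Hamiltonian is scalar and the state belongs to $\Ran\Omega$. This part, like the existence of $\Omega$, is in substance due to \cite{GN2}. We include short proofs.

The new point in Theorem \ref{A} is Proposition \ref{key}. Suppose that $\delta=1$ and that the limit lies on a hypersurface $g=0$. Using (H2) we show that $t\,g(D)$ has, in the limit, an exponential moment. Its characteristic function is then analytic. This function also has compact support, because $e^{i\sigma tg(D)}$ moves the particle by $\sigma t\nabla g$, while $|x|\le Ct$. Hence the state is zero. The argument never looks at the structure of the crossing.

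For Theorem \ref{B} we write the flow of $m+|q|+\varphi$ in the variables $x/t$ and $t^\delta q$. When $\delta<1$ it contracts volume. We choose $\varphi$ with a spiral symmetry so that the flow has an attracting equilibrium in a rotating frame. A Lyapunov function then gives a positive commutator, up to errors $\cO(h/t)=\cO(t^{\delta-2})$, which are integrable.

\section{Proofs}\label{proofs}

\subsection{Definitions and notations}\label{notation}

From now on (H1) holds and $t\ge1$. All symbols $o(\cdot)$ and $\cO(\cdot)$ refer to $t\to+\infty$, and to the norm in the case of operators. We write $\ad_GF=[G,F]$.

Fix $\chi\in C_0^\infty(\{|y|<2\};[0,1])$ equal to $1$ for $|y|\le1$. For $c>0$ put
$$
\chi_c=\chi\big(x/(ct)\big),\qquad W_t=(1-\chi_c)\varphi .
$$
Thus $W_t=\varphi$ for $|x|\ge2ct$. The constant $c$ in $W_t$ will be specified in each argument. For $F(x)=\int\widetilde F(p)e^{ip\cdot x}dp$ put $[F]_j=\int|p|^j|\widetilde F(p)|\,dp$. By scaling, and since $W_t=\sum_{l\ge0}(\chi_{2^{l+1}c}-\chi_{2^lc})\varphi$,
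\begin{equation}\label{four}
[\chi_c]_j=\cO(t^{-j}),\qquad[W_t]_j=\cO(t^{-j-\delta}).
\end{equation}
If $g$ is smooth with bounded derivatives, then
\begin{equation}\label{ad}
\ad_{g(D)}^lF=\int\widetilde F(p)e^{ip\cdot x}\big(g(D+p)-g(D)\big)^ldp,\qquad
\|\ad_{g(D)}^lF\|\le\|\nabla g\|_\infty^l[F]_l .
\end{equation}
We use the standard $h$-pseudodifferential calculus for scalar or matrix symbols $b$ with bounded derivatives \cite{DS,Ho,Zw}. This includes the bound $\|{\rm Op}_h(b)\|\le\sup\|b\|+o(1)$ and the sharp G\aa rding inequality ${\rm Op}_h^w(b)\ge-Ch$ for $b\ge0$.

\subsection{Effective Hamiltonian}

Let $O\subset\R^n$ be a ball which injects into $\T^*$. Let $\Phi_1,\dots,\Phi_N:O\to H^2(\T)$ be smooth, orthonormal in $L^2(\T)$, and span a subspace invariant under $P_0(k)$. For a real $\theta\in C_0^\infty(O)$ define $R:L^2(\R^n)\to L^2(\R^n;\mathbb C^N)$ by
\begin{equation}\label{R}
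\widehat{R\psi}(k)=\theta(k)\big(\langle\cU\psi(k),\Phi_j(k)\rangle\big)_{1\le j\le N}.
\end{equation}
Let $H(k)$ be a smooth, compactly supported Hermitian matrix which represents $P_0(k)$ in the basis $(\Phi_j)$ near $\supp\theta$. When $N=1$ we write $\lambda$ for $H$.

\begin{lemma}\label{eff}
We have $\|R\|\le\|\theta\|_\infty$, $RR^*=\theta(D)^2$ and $RP_0=H(D)R$. Moreover
$$
\|RF-FR\|\le C[F]_1,\qquad(1-\chi_{2c})R\chi_c=\cO(t^{-\infty}).
$$
\end{lemma}

\begin{proof}
The first three statements follow from \eqref{R}. Since $\cU(e^{ip\cdot x}\psi)(k)=\cU\psi(k-p)$, the operator $R_p=e^{-ip\cdot x}Re^{ip\cdot x}$ is obtained by replacing $\theta\Phi_j$ by $(\theta\Phi_j)(\cdot+p)$. Hence all derivatives of $p\mapsto R_p$ are bounded. The identity $RF=\int\widetilde F(p)e^{ip\cdot x}R_p\,dp$ gives the commutator bound. Now take $F=\chi_c$ and expand $R_p$ at $p=0$ with a remainder $\cO(|p|^j)$. The remainder contributes $\cO(t^{-j})$. Each other term has a left factor $\partial^\alpha\chi_c$, which is annihilated by $1-\chi_{2c}$.
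\end{proof}

For a real $\lambda\in C_0^\infty(\R^n)$ put $S_t(k)=t\lambda(k)+\int_1^tW_s(s\nabla\lambda(k))\,ds$. If $N=1$ and $|\nabla\lambda|\ge2c$ on $\supp\theta$, then \eqref{dollard} gives
\begin{equation}\label{UD}
U_D(t)R^*=R^*e^{-iS_t(D)} .
\end{equation}
Call a $C^1$ function $v(t)\in L^2(\R^n)$ an \emph{approximate solution} if $\|(i\partial_t-\lambda(D)-W_t)v(t)\|$ is integrable on $[1,\infty[$.

\begin{lemma}\label{scalar}
For $v_0\in\mathcal S(\R^n)$, the function $e^{-iS_t(D)}v_0$ is an approximate solution. For every approximate solution $v$, the vector $e^{iS_t(D)}v(t)$ converges as $t\to+\infty$.
\end{lemma}

\begin{proof}
Put $Y_t=x-t\nabla\lambda(D)$. Duhamel's formula gives
$$
\|(e^{ip\cdot x}-e^{itp\cdot\nabla\lambda(D)})v\|\le|p|\,\|Y_tv\|+Ct|p|^2\|v\|.
$$
Therefore, by \eqref{four},
\begin{equation}\label{dol}
\big\|\big(W_t(x)-W_t(t\nabla\lambda(D))\big)v\big\|\le Ct^{-1-\delta}\big(\|Y_tv\|+\|v\|\big).
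\end{equation}
For $v(t)=e^{-iS_t(D)}v_0$ we have $\|Y_tv(t)\|=\cO(t^{1-\delta}\log t)$, because $\nabla(S_t-t\lambda)$ obeys this bound. As $\delta>\frac12$, the right side of \eqref{dol} is integrable. This proves the first statement.

For the second, Duhamel's formula and density allow us to assume that $v$ is an exact solution with $xv(1)\in L^2$. By \eqref{ad},
$$
\partial_tY_t+i[\lambda(D)+W_t,Y_t]=-it[W_t,\nabla\lambda(D)]=\cO(t^{-\delta}).
$$
So again $\|Y_tv(t)\|=\cO(t^{1-\delta}\log t)$, and \eqref{dol} shows that the derivative of $e^{iS_t(D)}v(t)$ is integrable.
\end{proof}

\begin{proposition}\label{exist}
The limit \eqref{wave} exists, $P\Omega=\Omega P_0$, and $\Ran\Omega$ is a closed subspace of $\Hc(P)$.
\end{proposition}

\begin{proof}
Consider the vectors $R^*v_0$ with $N=1$, $\hat v_0\in C_0^\infty(\{\theta\ne0\})$, and $|\nabla\lambda|\ge5c$ on $\supp\theta$ for some $c>0$. They span a dense subspace, since $\nabla\lambda_p\ne0$ almost everywhere. Let $v(t)=e^{-iS_t(D)}v_0$. Then $U_D(t)R^*v_0=R^*v(t)$, and
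$$
(i\partial_t-P)R^*v=R^*(i\partial_t-\lambda(D)-W_t)v+(R^*W_t-W_tR^*)v-\varphi\chi_cR^*v .
$$
The first two terms are integrable by Lemmas \ref{eff} and \ref{scalar}. Since $S_t/t\to\lambda$ in $C^\infty$, non-stationary phase gives $\chi_{2c}v(t)=\cO(t^{-\infty})$. So the last term is $\cO(t^{-\infty})$ by Lemma \ref{eff}. Cook's argument now shows that the isometry $\Omega$ exists.

By dominated convergence, $U_D(t)^{-1}U_D(t+s)\to e^{-isP_0}$ strongly, whence $e^{-isP}\Omega=\Omega e^{-isP_0}$. As $P_0$ has no eigenvalues, $\Ran\Omega\subset\Hc(P)$.
\end{proof}

\subsection{Propagation estimates}\label{prop}

Let $E_0\notin\mathcal T$, let $I$ and $X$ be as in \eqref{micro}, and put
$$
A=\tfrac12\big(X(D)\cdot x+x\cdot X(D)\big).
$$
For a simple band one may take $X$ proportional to $\nabla\lambda$, which gives the conjugate operator of \cite{DZ}. The operator $A$ generates the flow of $X$ in Fourier space, so it is self-adjoint and $e^{isA}$ preserves $H^2(\R^n)$. Since $X(D)$ commutes with $P_0$, we have $i[P_0,A]=2X(D)\cdot D$. This operator acts in the fibre as $X(k)\cdot\nabla_kP_0(k)$.

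For $j\ge1$, $\ad_A^jP_0$ is a Fourier multiplier of size $\cO(\langle\xi\rangle)$, and $\langle x\rangle^{\delta}\ad_A^j\varphi$ is bounded by the pseudodifferential calculus. Hence $\ad_A^jf(P)$ is bounded for all $j$ and all $f\in C_0^\infty(\R)$. Also $f(P)-f(P_0)$ is compact from $L^2$ to $H^1$. Thus \eqref{micro} gives
$$
f(P)\,i[P,A]\,f(P)\ge\tfrac12f(P)^2+\text{compact},\qquad f\in C_0^\infty(I;\R).
$$
By Mourre's theory \cite{Mo}, the eigenvalues of $P$ can accumulate only in $\mathcal T$. Moreover, if $E_0$ is not an eigenvalue, we can shrink $I$ so that $1_I(P)i[P,A]1_I(P)\ge\frac141_I(P)$.

We use the minimal velocity theorem of Hunziker, Sigal and Soffer \cite[Theorem 1.1]{HSS}. It states that this strict inequality and the boundedness of all $\ad_A^jf(P)$ imply
\begin{equation}\label{hss}
1(A\le a+t/8)\,e^{-itP}f(P)\,1(A\ge a)=\cO(t^{-\infty}),\qquad f\in C_0^\infty(I),\ a\in\R .
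\end{equation}

Call \emph{admissible} a vector $\psi=f(P)1(A\ge a)\psi_0$, with $I,A,f,a$ as above and $\psi_0\in L^2$. The union of $\mathcal T$ and the set of eigenvalues is closed and countable. So the admissible vectors span a dense subspace of $\Hc(P)$. This remains true if the intervals $I$ are required to avoid a further closed countable set. For admissible $\psi$ we put $\psi(t)=e^{-itP}\psi$, and fix $f_1\in C_0^\infty(I;[0,1])$ equal to $1$ on $\supp f$.

\begin{lemma}\label{vel}
Let $\psi$ be admissible. For $c$ small enough and $C$ large enough, there is a solution $u(t)$ of $i\partial_tu=(P_0+W_t)u$ such that
\begin{equation}\label{loc}
u(t)-\psi(t)\to0,\qquad\chi_{4c}u(t)\to0,\qquad(1-\chi_C)u(t)\to0 .
\end{equation}
\end{lemma}

\begin{proof}
Take a real $F\in C_0^\infty(]-\frac1{16},\frac1{16}[)$ equal to $1$ near $0$, and put $A_1=t^{-1}\chi_{8c}A\chi_{8c}$. We have $\|A_1\|\le C'c+\cO(t^{-1})$, so $F(A_1)=1$ for $c$ small and $t$ large. Also
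$$
t^{-1}A\chi_{4c}-\chi_{4c}A_1=t^{-1}[A,\chi_{4c}]\chi_{8c}=\cO(t^{-1}).
$$
Writing $F$ as a Fourier integral and using Duhamel's formula, we get $F(A/t)\chi_{4c}=\chi_{4c}+\cO(t^{-1})$. The adjoint of this relation and \eqref{hss} give $\chi_{4c}\psi(t)=\cO(t^{-1})$.

Since $\psi(t)$ is bounded in $H^2$, interpolation yields $\|\chi_{4c}\psi(t)\|_{H^1}=\cO(t^{-1/2})$. Hence
$$
(i\partial_t-P_0-W_t)(1-\chi_{2c})\psi(t)=\cO(t^{-3/2}).
$$
Duhamel's formula provides $u$ with the first two properties.

For the third, let $F_1\in C_0^\infty(]0,1[;\R)$ with $\int F_1^2=1$, and let $F_2(r)=\int_{-\infty}^rF_1^2$. We evaluate both functions at $(\langle x\rangle-C_0s)/t$, where $0\le s\le t$. Here $C_0=\|f_1(P)bf_1(P)\|$ and $b=i[P,\langle x\rangle]$. By the Helffer--Sj\"ostrand formula, $F_1\psi(s)=f_1(P)F_1\psi(s)+\cO(t^{-1})$ in $H^1$, uniformly in $s$. Thus
$$
\frac d{ds}\langle F_2\psi(s),\psi(s)\rangle=\frac1t\big\langle(b-C_0)F_1\psi(s),F_1\psi(s)\big\rangle\le C't^{-2}.
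$$
At $s=0$ the expectation of $F_2$ tends to $0$ as $t\to\infty$. Integrating up to $s=t$, we obtain $1(|x|\ge(C_0+1)t)\psi(t)\to0$.
\end{proof}

Let $U(t)$ be the propagator of $P_0+W_t$, with $U(1)=1$. For $g\in C^\infty(\T^*)$, the derivative of $U(t)^*g(D)U(t)$ is $iU(t)^*[W_t,g(D)]U(t)=\cO(t^{-1-\delta})$. So this family converges in norm. The limits extend to a unital $*$-representation of $C(\T^*)$. Hence there is a projection-valued measure $\mathsf Q$ on $\T^*$, the asymptotic quasi-momentum, such that
\begin{equation}\label{Q}
\lim_{t\to+\infty}U(t)^*g(D)U(t)=\int g\,d\mathsf Q .
\end{equation}

\begin{lemma}\label{crit}
Let $\psi$ and $u$ be as in Lemma \ref{vel}, with $4c\|X\|_\infty\le1$. Let $\mathcal Z$ be the projection on $\T^*$ of the compact set $\Sigma_{\rm s}\cap(\T^*\times\supp f_1)$. If $\mathsf Q(\mathcal Z)u(1)=0$, then $\psi\in\Ran\Omega$.
\end{lemma}

\begin{proof}
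Let $\varepsilon>0$. By \eqref{Q} there is $\rho\in C_0^\infty(\T^*\setminus\mathcal Z;[0,1])$ with $\lim\|(1-\rho(D)^2)u(t)\|\le\varepsilon$. The operator $f_1(P)^2-f_1(P_0)^2$ is compact, and $\psi(t)$ tends weakly to $0$ by \eqref{loc}. Therefore
$$
\limsup\|\psi(t)-\rho(D)^2f_1(P_0)^2u(t)\|\le\varepsilon .
$$
All points of $\Sigma\cap(\supp\rho\times\supp f_1)$ are regular. A quadratic partition of unity near this compact set writes $\rho(D)^2f_1(P_0)^2$ as a finite sum of terms $R^*R$, with $N=1$ and $\lambda(\supp\theta)\subset I$.

For each term, \eqref{micro} gives $X\cdot\nabla\lambda\ge\frac12$, hence $|\nabla\lambda|\ge2c$, on $\supp\theta$. By Lemma \ref{eff}, $Ru(t)$ is an approximate solution. By \eqref{UD} and Lemma \ref{scalar}, $U_D(t)^{-1}R^*Ru(t)=R^*e^{iS_t(D)}Ru(t)$ converges. Since $\varepsilon$ is arbitrary, $U_D(t)^{-1}\psi(t)$ converges to some $\psi_+$, and $\psi=\Omega\psi_+$.
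\end{proof}

\subsection{Proof of asymptotic completeness}\label{pA}

\begin{proposition}\label{key}
Assume {\rm(H2)}. Let $u$ be as in Lemma \ref{vel}, and let $K\subset\T^*$ be a compact set satisfying \eqref{K}. Then $\mathsf Q(K)u(1)=0$.
\end{proposition}

\begin{proof}
We take $\delta=1$. Put $w=\mathsf Q(K)u(1)$, $w(t)=U(t)w$ and $G=g(D)$, with $g$ from \eqref{K}. By \eqref{Q}, for every $\varepsilon>0$ there is $g_\varepsilon\in C^\infty(\T^*)$ with $\limsup\|w(t)-g_\varepsilon(D)u(t)\|\le\varepsilon$. The commutators of $g_\varepsilon(D)$ with $\chi_{4c}$ and $\chi_C$ tend to $0$, so \eqref{loc} gives
\begin{equation}\label{locw}
\chi_{4c}w(t)\to0,\qquad(1-\chi_C)w(t)\to0 .
\end{equation}
Set $w_j(t)=t^jG^jw(t)$ and $M_j=\limsup\|w_j(t)\|$.

\smallskip
\emph{Step 1: the $M_j$ are finite.} For $j\ge1$ we have $U(t)^*G^jw(t)\to\int g^j\,d\mathsf Q\,w=0$, since $g$ vanishes on $K$. Integrate the derivative of this vector from $t$ to $\infty$, and use the Leibniz formula
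\begin{equation}\label{leib}
G^jF=\sum_{l=0}^j\binom jl(\ad_G^lF)\,G^{j-l}.
\end{equation}
We get
\begin{equation}\label{mom}
\|w_j(t)\|\le\sum_{l=1}^j\binom jl\,t^j\int_t^\infty\big\|s^{1+l}(\ad_G^lW_s)\,w_{j-l}(s)\big\|\,\frac{ds}{s^{1+j}} .
\end{equation}
By \eqref{four} and \eqref{ad}, $s^{1+l}\ad_G^lW_s$ is bounded uniformly in $s$. By induction, $M_j<\infty$ for all $j$.

\smallskip
\emph{Step 2: $\chi_{2c}w_j(t)\to0$ for all $j$.} Let $z(t)=\chi_{4c}w(t)$. By Step 1, \eqref{leib} and the bound $\ad_G^l\chi_{4c}=\cO(t^{-l})$, each $t^jG^jz(t)$ is bounded. Hence
$$
\|t^jG^jz(t)\|^2\le\|t^{2j}G^{2j}z(t)\|\,\|z(t)\|\to0 .
$$
The operator $G^j$ is a sum of lattice translations with rapidly decreasing coefficients. So $\chi_{2c}G^j(1-\chi_{4c})=\cO(t^{-\infty})$, and the claim follows.

\smallskip
\emph{Step 3: factorial bounds.} Fix $l\ge1$. In \eqref{ad}, replace $g(D+p)-g(D)$ by $p\cdot\nabla g(D)$. The error is $\cO([W_t]_{l+1})$. Thus, in the left quantization,
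$$
t^{1+l}\ad_G^lW_t=b_l(x,D)+\cO(t^{-1}),\qquad b_l(x,\xi)=t^{1+l}\big(\nabla g(\xi)\cdot D_x\big)^lW_t(x).
$$
The symbol $b_l$ has bounded derivatives in $(x/t,\xi)$, so the calculus with $h=1/t$ applies. On the support of $1-\chi_{2c}$ we have $|x|\ge2ct$ and $W_t=\varphi$. By (H2) and the multinomial formula, there is $C_1$ independent of $l$ such that
$$
\limsup\big\|(1-\chi_{2c})b_l(x,D)\big\|\le\limsup\ \sup_{x,\xi}|(1-\chi_{2c})b_l|\le C_1^l\,l!\,.
$$
On the other hand $\chi_{2c}b_l(x,D)w_{j-l}(t)\to0$, by Step 2 and because $[\chi_{2c},b_l(x,D)]\to0$. Now \eqref{mom} gives
$$
M_j\le\frac1j\sum_{l=1}^j\binom jlC_1^l\,l!\,M_{j-l},\qquad\text{so that}\qquad
\frac{M_j}{j!}\le\sum_{l=1}^jC_1^l\frac{M_{j-l}}{(j-l)!}.
$$
By induction,
\begin{equation}\label{fact}
M_j\le(2C_1)^j\,j!\,\|w\| .
\end{equation}

\smallskip
\emph{Step 4: the uncertainty principle.} Let $\nu_t$ be the spectral measure of $tG$ in the state $w(t)$. These measures have mass $\|w\|^2$ and bounded second moments. Along some sequence $t\to\infty$ they converge weakly to a measure $\nu$ of the same mass, and $\int|r|^jd\nu(r)\le\|w\|M_j$. By \eqref{fact}, $\nu$ has an exponential moment. Hence
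$$
\Psi(\sigma)=\int e^{i\sigma r}d\nu(r)=\lim\big\langle e^{i\sigma tG}w(t),w(t)\big\rangle
$$
is real analytic on $\R$. The limit is taken along the same sequence.

Choose $\rho\in C^\infty(\T^*)$ equal to $1$ on $K$, with $|\nabla g|\ge c_0>0$ on $\supp\rho$. By \eqref{Q}, $w(t)=\rho(D)w(t)+o(1)$. Together with \eqref{locw}, this gives
$$
|\Psi(\sigma)|\le\|w\|^2\limsup\big\|\chi_Ce^{i\sigma tG}\rho(D)\chi_C\big\| .
$$
The operator $e^{i\sigma tG}\rho(D)$ is the sum of the translations by $\gamma\in\Gamma$, with coefficients
$$
\frac1{|\T^*|}\int_{\T^*}e^{i(\sigma tg(k)-\gamma\cdot k)}\rho(k)\,dk .
$$
Between the two cut-offs only the $\cO(t^n)$ terms with $|\gamma|\le4Ct$ survive. If $c_0|\sigma|>4C$, their coefficients are $\cO(t^{-\infty})$ by non-stationary phase, uniformly in $\gamma$. Thus $\Psi(\sigma)=0$ for large $|\sigma|$. By analyticity, $\|w\|^2=\Psi(0)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
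By Proposition \ref{exist}, it suffices to show that $\Ran\Omega$ contains a total subset of $\Hc(P)$.

In case a), Lemma \ref{strat} a) and Proposition \ref{key} give $\mathsf Q(\mathcal Z)u(1)=0$ for every admissible $\psi$. So $\psi\in\Ran\Omega$ by Lemma \ref{crit}.

In case b), the energies of the points of $\Sigma_{\rm s}$ form a closed countable set, by Lemma \ref{strat} c). We use only admissible vectors whose interval $I$ avoids this set. Then $\mathcal Z=\emptyset$, and Lemma \ref{crit} applies again.
\end{proof}

\subsection{Proof of incompleteness}\label{pB}

Assume (H3) and $\frac12<\delta<1$. We use linear coordinates in $x$, and the dual coordinates in $k$, in which $\nabla q_1(k_0),\nabla q_2(k_0),\nabla m(k_0)$ are the basis vectors $e_1,e_2,e_3$. This affects neither the conditions on $\varphi$ nor Lemma \ref{eff}. Write $x=(x',x'')\in\R^2\times\R^{n-2}$. Let $J$ be the generator of the rotations in $x'$, so that $Je_1=e_2$, $Je_2=-e_1$, and $Je_j=0$ for $j\ge3$.

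\medskip
\emph{Step 1: the potential.} For a real quadratic polynomial $F$ on $\R^2$, put
$$
\varphi_0(x)=|x|^{-\delta}F\big(e^{-(\log|x|)J}x'/|x|\big),\qquad x\ne0 .
$$
This function is real analytic, and
\begin{equation}\label{spiral}
\varphi_0(te^{\tau J}y)=t^{-\delta}\varphi_0(y),\qquad\tau=\log t .
\end{equation}
Let $\varphi$ be smooth and equal to $\varphi_0$ for $|x|\ge1$. The Cauchy estimates on the unit sphere and \eqref{spiral} give (H1) and \eqref{an}.

Put $y_*=\frac12e_1-\frac12e_2+e_3$ and $b=\frac{1+\delta}2$. For $y''=y_*''$, the map $y'\mapsto e^{-(\log|y|)J}y'/|y|$ is a diffeomorphism of $\R^2$ onto the unit disc. So we can choose $F$ such that
\begin{equation}\label{jet}
\nabla_{y'}\varphi_0(y_*)=(\delta,-1),\qquad\nabla^2_{y'}\varphi_0(y_*)={\rm diag}(d_1,d_2),
\end{equation}
where $d_2=2(b^2-1)$ and $d_1=(1+b^2)^2-b^2d_2$.

\medskip
\emph{Step 2: a classical attractor.} Let $\lambda_+=m+|q|$, and let
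$$
\mathbf D=\partial_t+\nabla\lambda_+(\xi)\cdot\nabla_x-\nabla\varphi_0(x)\cdot\nabla_\xi
$$
be the derivative along the Hamilton flow. Introduce
$$
y=t^{-1}e^{-\tau J}x\in\R^n,\qquad\kappa=t^\delta e^{-\tau J}q(\xi)\in\R^2\subset\R^n .
$$
By \eqref{spiral}, $\nabla\varphi_0(x)=t^{-1-\delta}e^{\tau J}\nabla\varphi_0(y)$. Hence, for $(y,\kappa)$ near $(y_*,e_1)$ and uniformly in $t$,
\begin{equation}\label{flow}
\begin{aligned}
t\,\mathbf Dy&=-(1+J)y+e_3+\kappa/|\kappa|+\cO(|\xi-k_0|),\\
t\,\mathbf D\kappa&=(\delta-J)\kappa-\nabla_{y'}\varphi_0(y)+\cO(|\xi-k_0|).
\end{aligned}
\end{equation}
Let $\mathcal X$ be the autonomous vector field obtained by dropping the errors. By \eqref{jet} it vanishes at $(y_*,e_1)$. Its linearization there is block triangular. The block of $y''$ is $-1$, and the block of $(y',\kappa)$ is
$$
\Lambda=\begin{pmatrix}-1-J&{\rm diag}(0,1)\\-{\rm diag}(d_1,d_2)&\delta-J\end{pmatrix}.
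$$
By the choice of $d_1$ and $d_2$,
$$
\det\Big(\mu+\frac{\delta-1}2-\Lambda\Big)=\big((\mu+b)^2+1\big)\big((\mu-b)^2+1\big)-d_1+d_2(\mu^2-b^2)=\mu^4 .
$$
So the only eigenvalue of $\Lambda$ is $(\delta-1)/2<0$. By Lyapunov's theorem there are a positive definite quadratic form $L$ in $(y-y_*,\kappa-e_1)$ and $c_1,\varepsilon>0$ such that $\mathcal XL\le-c_1L$ on $\{L\le2\varepsilon\}$. We take $\varepsilon$ so small that $|y-y_*|\le\frac14$ and $|\kappa-e_1|\le\frac14$ on this set.

Let $R$ and $H$ be given by \eqref{R} with $N=2$, for a smooth frame of the spectral subspace in (H3). We take $0\le\theta\le1$ and $\theta=1$ near $k_0$. Let $\beta\in C^\infty(\R)$ be non-increasing, equal to $1$ on $]-\infty,1]$ and to $0$ on $[2,\infty[$. Put
$$
a(t,x,\xi)=\beta(L/\varepsilon)\,\theta_1(\xi),
$$
where $\theta_1\in C_0^\infty(\R^n;[0,1])$ equals $1$ near $k_0$ and $\theta=1$ near $\supp\theta_1$. By \eqref{flow}, if $\supp\theta_1$ is small enough, then $\mathbf DL\le0$ for $\varepsilon\le L\le2\varepsilon$ and $\xi\in\supp\theta_1$.

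Denote by $S(t^r)$ the class of symbols $p$ such that $(t\partial_t)^j\partial_x^\alpha\partial_\xi^{\alpha'}p=\cO(t^{r-|\alpha|+\delta|\alpha'|})$ for all $j,\alpha,\alpha'$. In the variables $(x/t,t^\delta\xi)$ this is the usual semi-classical class, with $h=t^{\delta-1}$. We have $a\in S(1)$, and
\begin{equation}\label{Da}
\mathbf Da=a_0+a_1,\qquad0\le a_0\in S(t^{-1}),\qquad a_1\in S(t^{-1-\delta}).
\end{equation}
Here $a_1$ is the term in which $\mathbf D$ falls on $\theta_1$. Note that $t^{-1-\delta}\le t^{\delta-2}$.

\medskip
\emph{Step 3: a positive commutator.} Take $c=\frac18$ in $W_t$, and $t$ large. Near $\supp a$ we have $W_t=\varphi_0$ and $\chi_{2c}=0$, and $|q|$ is comparable to $t^{-\delta}$. So $t^{-\delta}|q|^{-1}$ and the upper eigenprojector
$$
\Pi=\tfrac12\big(1+(H-m)/|q|\big)
$$
of $H(\xi)$ satisfy the estimates of $S(1)$ there. Since $\Pi(\nabla H)\Pi=(\nabla\lambda_+)\Pi$, and $\nabla\Pi$ is off-diagonal with respect to $\Pi$,
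$$
(\partial_ta)\Pi+\tfrac12\big((\nabla H)\Pi+\Pi\nabla H\big)\cdot\nabla_xa-\nabla W_t\cdot\nabla_\xi(a\Pi)=(\mathbf Da)\Pi+\mathcal N .
$$
Here $\mathcal N\in S(t^{-1})$ is Hermitian, off-diagonal, and supported in $\supp a$. To cancel it, put
$$
B=a\Pi+B_1,\qquad B_1=\frac i{2|q|}[\Pi,\mathcal N]\in S(t^{\delta-1}).
$$
Then $B$ is Hermitian. As $H=m-|q|+2|q|\Pi$, we have $i[H,B]=-[\Pi,[\Pi,\mathcal N]]=-\mathcal N$.

Let $B^w=B^w(t,x,D)$ be the Weyl quantization of $B$, and expand its commutator with $H(D)+W_t$ to first order. The first-order terms containing $B_1$, and also $\partial_tB_1$, belong to $S(t^{\delta-2})$. The second-order remainders are controlled by $\partial_\xi^2H\,\partial_x^2B\in S(t^{-2})$ and $\partial_x^2W_t\,\partial_\xi^2B\in S(t^{\delta-2})$. So \eqref{Da} and the sharp G\aa rding inequality give
\begin{equation}\label{pos}
\partial_tB^w+i[H(D)+W_t,B^w]=(a_0\Pi)^w+\cO(t^{\delta-2})\ge-Ct^{\delta-2}.
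\end{equation}

Let $\|\psi_1\|=1$, $\psi_1(t)=e^{-itP}\psi_1$ and $v(t)=R\psi_1(t)$. By Lemma \ref{eff},
$$
i\partial_tv=(H(D)+W_t)v+R\chi_c\varphi\,\psi_1(t)+\cO(t^{-1-\delta}).
$$
Since $B^w\chi_{2c}=\cO(t^{-\infty})$, the same lemma gives $B^wR\chi_c=\cO(t^{-\infty})$. Hence, with $C$ independent of $\psi_1$,
\begin{equation}\label{mono}
\frac d{dt}\langle B^wv(t),v(t)\rangle\ge-Ct^{\delta-2}.
\end{equation}

\medskip
\emph{Step 4: a trapped state.} For $t_0$ large, choose $(x_0,\xi_0)$ with $\xi_0-k_0=\cO(t_0^{-\delta})$ such that $(y,\kappa)=(y_*,e_1)$ at time $t_0$. This is possible because $q$ is a submersion at $k_0$. Put
$$
\hat v_0(\xi)=\ell^{n/2}f_0\big(\ell(\xi-\xi_0)\big)e^{-ix_0\cdot\xi}\,\mathbf e,\qquad\ell=t_0^{(1+\delta)/2},
$$
where $f_0\in C_0^\infty(\R^n)$ has norm one and $\mathbf e$ is a unit vector in $\Ran\Pi(\xi_0)$. Since $t_0^\delta\ll\ell\ll t_0$, we have $\langle B^w(t_0)v_0,v_0\rangle\to1$ as $t_0\to\infty$. For large $t_0$ we also have $RR^*v_0=v_0$ and $\|R^*v_0\|=1$. Take $\psi_1=e^{it_0P}R^*v_0$. The right side of \eqref{mono} is integrable, so we can fix $t_0$ such that
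$$
\langle B^wR\psi_1(t),R\psi_1(t)\rangle\ge\tfrac34\qquad\text{for all }t\ge t_0 .
$$

Let $\zeta_t(x)=\zeta(y)$, where $\zeta\in C_0^\infty(\{|y-y_*|<\frac12\};[0,1])$ equals $1$ for $|y-y_*|\le\frac13$. By the calculus and Lemma \ref{eff},
\begin{equation}\label{zeta}
B^wR=B^wR\,\zeta_t+o(1),\qquad\|B^w\|\le1+o(1).
\end{equation}
Let $\psi$ be the projection of $\psi_1$ on $\Hc(P)$, and $\psi(t)=e^{-itP}\psi$. The orbit of $\psi_1-\psi$ is relatively compact, and $\zeta_t\to0$ strongly. Therefore
\begin{equation}\label{trap}
\|\psi\|\le1,\qquad\liminf\langle B^wR\psi(t),R\psi(t)\rangle\ge\tfrac34 .
\end{equation}

\medskip
\emph{Step 5: conclusion.} Let $K_t\subset\T^*$ be the image of $\{k\in\supp\theta;\ |q(k)|\le2t^{-\delta}\}$. Its measure tends to $0$. Since $|q|\le\frac54t^{-\delta}$ on $\supp B$, we have $B^wR=B^wR\,1_{K_t}(D)+o(1)$. A unitary operator $U_0(t)$ which commutes with the translations of $\Gamma$ also commutes with $1_{K_t}(D)$. So for every $f\in L^2$,
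$$
\|1_{K_t}(D)U_0(t)f\|=\|1_{K_t}(D)f\|\to0 .
$$
Thus $B^wRU_0(t)f\to0$. Together with \eqref{trap}, this proves a).

By \eqref{zeta} and \eqref{trap}, $\liminf\|\zeta_t\psi(t)\|^2\ge\frac34$. Let $t\to\infty$ first along $\log t\in2\pi\mathbb N$ and then along $\log t\in\pi+2\pi\mathbb N$. A weak limit of the distribution of $x/t$ would give mass at least $\frac34$ to each of the closed balls of radius $\frac12$ centred at $y_*$ and $e^{\pi J}y_*$. These centres are at distance $\sqrt2$, so the balls are disjoint. This contradicts $\|\psi\|\le1$ and proves b).

Finally, a) with $U_0=U_D$ shows that $\Hc(P)\ominus\Ran\Omega\ne\{0\}$. This subspace is invariant under $e^{-itP}$ and contains no eigenvector of $P$, so its dimension is infinite. Theorem \ref{B} is proved. \hfill$\square$

\end{document}
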